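\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stationary half-harmonic maps]{Energy identity and global regularity for stationary half-harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity for stationary $1/2$-harmonic maps in every dimension $m\ge2$ and for every closed target manifold: the density of a defect measure is almost everywhere a finite sum of energies of $1/2$-harmonic lines, and the necks between these bubbles carry no length. For spheres the density is an integer multiple of $\pi$. We also prove that stationary $1/2$-harmonic maps of bounded energy are bounded in $W^{1,1}_{\rm loc}$, which is optimal. Both results follow from a packing estimate for the flatness of the energy measure.
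\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background}
Half-harmonic maps were introduced by Da Lio and Rivi\`ere \cite{DR1,DR2}, who proved their regularity on the line. The theory in higher dimensions was developed by Moser \cite{Mo} and Millot and Sire \cite{MS}, and was extended to all orders $s\in(0,1)$ for sphere-valued maps by Millot, Pegon and Schikorra \cite{MPS}.

Let $N\subset\R^d$ be a smooth closed submanifold, $\Omega\subset\R^m$ an open set, and
\[
\E_s(u,\Omega)=\frac{\gamma_{m,s}}4\iint_{(\R^m\times\R^m)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(x')|^2}{|x-x'|^{m+2s}}\,dx\,dx'.
\]
The constant is chosen so that $\E_s(u,\R^m)=\frac12\|(-\Delta)^{s/2}u\|_{L^2}^2$. We write $\widehat H^s_\Lambda(\Omega,N)$ for the measurable maps $u:\R^m\to N$ with $\E_s(u,\Omega)<\Lambda$, and $D_r$ for the ball of radius $r$ in $\R^m$.

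\begin{definition}
A map of finite energy is \emph{weakly $s$-harmonic} in $\Omega$ if it is critical for $\E_s(\cdot,\Omega)$ under the variations $\pi_N(u+t\varphi)$, where $\varphi\in C_c^\infty(\Omega,\R^d)$ and $\pi_N$ is the nearest point projection. It is \emph{stationary} if it is also critical under the variations $u(x+t\psi(x))$, $\psi\in C_c^\infty(\Omega,\R^m)$. A \emph{half-harmonic line} is a nonconstant weakly $1/2$-harmonic map $\omega:\R\to N$ with $\E(\omega):=\E_{1/2}(\omega,\R)<\infty$.
\end{definition}

Half-harmonic lines are smooth \cite{DR2,DL}. Their harmonic extensions parametrize branched minimal discs with free boundary on $N$, and $\E(\omega)$ is the area of the disc; see \cite[Section 4]{MS}.

He, Xiang and Zheng used the quantitative stratification of Cheeger and Naber \cite{CN} to obtain estimates across the singular set.

\begin{theorem}[\cite{HXZ1}]\label{thm:HXZ}
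Let $m\ge2$ and let $u\in\widehat H^s_\Lambda(D_4,\mathbb S^{d-1})$ be stationary if $s>1/2$, and energy minimizing if $s\le1/2$. Then $\int_{D_1}|\nabla u|^p\le C(m,s,\Lambda,p)$ for $1\le p<2$.
\end{theorem}

They have since sharpened this result \cite{HXZ2}. Its proof rests on strong compactness. For stationary maps into spheres, compactness holds at every order except $s=1/2$ \cite{MPS}. At that order it fails, as the maps
\begin{equation}\label{eq:example}
u_\lambda(x)=\frac{x_1-\mathrm i\lambda}{x_1+\mathrm i\lambda}\in\mathbb S^1,\qquad \lambda\downarrow0,
\end{equation}
show: their energy concentrates on $\{x_1=0\}$.

In general, let $u_i\in\widehat H^{1/2}_\Lambda(D_4,N)$ be stationary, and let $u_i^e$ be their harmonic extensions to $\R^{m+1}_+$. Along a subsequence, $u_i^e\wto U$ in $H^1(B_1^+)$ and, as measures on $B_1^+\cup D_1$,
\begin{equation}\label{eq:defect}
\tfrac12|\nabla u_i^e|^2\,dX\wto\tfrac12|\nabla U|^2\,dX+\nu,\qquad \nu=\theta\,\HH^{m-1}\llcorner\Sigma .
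\end{equation}
Here $\Sigma\subset D_1$ is relatively closed and $(m-1)$-rectifiable, and $\theta>0$. This structure goes back to Lin \cite{Lin} for harmonic maps and to Millot and Sire \cite{MS} for the fractional Ginzburg--Landau equation. See \cite{DHS} for the parabolic case and for further references.

The basic question about \eqref{eq:defect} is whether the lost energy $\theta$ is entirely accounted for by bubbles. For $m=1$ the answer is yes, by the work of Da Lio \cite{DL}, Laurain and Petrides \cite{LP}, Da Lio, Laurain and Rivi\`ere \cite{DLR}, and Jost, Liu and Zhu \cite{JLZ}. For $m\ge2$ it has, to our knowledge, remained open.

For classical harmonic maps in higher dimensions, the energy identity is due to Lin and Rivi\`ere \cite{LR} for spheres and to Naber and Valtorta \cite{NV2} for general targets. The related $W^{2,1}$ estimate is the subject of the recent preprint \cite{W21}. These interior results do not apply here: the concentration takes place on the free boundary, and the reflection of $u^e$ across it is not a harmonic map.

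\subsection{Main results}
From now on $m\ge2$, $s=1/2$, and $N$ is an arbitrary smooth closed submanifold of $\R^d$.

\begin{theorem}[Energy identity]\label{thm:EI}
Let $u_i\in\widehat H^{1/2}_\Lambda(D_4,N)$ be stationary $1/2$-harmonic maps satisfying \eqref{eq:defect}. For $\HH^{m-1}$-a.e.\ $x\in\Sigma$ there are finitely many half-harmonic lines $\omega_1,\dots,\omega_J$ in $N$ such that
\[
\theta(x)=\sum_{j=1}^J\E(\omega_j).
\]
They arise as follows. Let $\mathbf n$ be a unit normal to $\Sigma$ at $x$. Along a subsequence there are segments $I_i$ parallel to $\mathbf n$ and shrinking to $x$, points $x_i^j\in I_i$, and radii $r_i^j=o(|I_i|)$, such that:
\begin{enumerate}
\item the maps $x'\mapsto u_i(x_i^j+r_i^jx')$ converge to $\omega_j(\mathbf n\cdot x')$, locally smoothly outside finitely many hyperplanes orthogonal to $\mathbf n$;
\item $\dfrac{r_i^j}{r_i^l}+\dfrac{r_i^l}{r_i^j}+\dfrac{|x_i^j-x_i^l|}{r_i^j+r_i^l}\to\infty$ for $j\ne l$;
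\item $u_i$ is smooth along $I_i$, and neither energy nor length is lost in the necks:
\[
\frac12\int_{I_i\times(0,|I_i|)}|\nabla u_i^e|^2\,d\HH^2\to\theta(x),\qquad
\int_{I_i}|\partial_{\mathbf n}u_i|\,d\HH^1\to\sum_{j=1}^J\int_\R|\omega_j'| .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Quantization]\label{cor:sphere}
If $N=\mathbb S^{d-1}$, then $\theta(x)/\pi$ is a positive integer for $\HH^{m-1}$-a.e.\ $x\in\Sigma$.
\end{corollary}

The second result is the counterpart of Theorem \ref{thm:HXZ} at the order where compactness fails.

\begin{theorem}[Integrability estimates]\label{thm:int}
Let $u\in\widehat H^{1/2}_\Lambda(D_4,N)$ be a stationary $1/2$-harmonic map. Then $u\in W^{1,1}(D_1)$ and
\[
\int_{D_1}|\nabla u|\,dx+\int_{D_1}\sup_{0<z<1}|\nabla u^e(x,z)|\,dx+\int_{B_1^+}|\nabla^2u^e|\,dX\le C(m,N,\Lambda).
\]
Moreover $\int_{D_1}|\nabla^ju|^{1/j}\le C(m,N,\Lambda,j)$ for every $j\ge1$, where the derivatives are taken on the regular set.
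\end{theorem}

This is optimal. For the maps \eqref{eq:example}, $\int_{D_1}\Phi(|\nabla u_\lambda|)\to\infty$ whenever $\Phi\ge0$ and $\Phi(t)/t\to\infty$.

Both theorems follow from one estimate. Extend $u^e$ evenly to $\R^{m+1}$ and put $\mu=|\nabla u^e|^2dX$. The Jones number \cite{Jo} of $\mu$ at $x\in\R^m$ and scale $r$ is given by
\begin{equation}\label{eq:beta}
\beta(x,r)^2=\inf_P\ r^{-m-1}\int_{B_r(x)}\dist(X,P)^2\,d\mu ,
\end{equation}
where $P$ runs over the affine $(m-1)$-planes of $\R^m$. Let $b(x,r)=\beta(x,r)$ if $\mu(B_r(x))>\ep_1r^{m-1}$, and $b(x,r)=0$ otherwise. The constant $\ep_1(m,N)$ is fixed in Section \ref{sec:2}.

\begin{theorem}[Packing estimate]\label{thm:pack}
Under the assumptions of Theorem \ref{thm:int}, for every $p>0$,
\[
\sum_{l\ge5}2^l\int_{D_1}b(x,2^{-l})^p\,dx\le C(m,N,\Lambda,p).
\]
\end{theorem}

The monotonicity formula naturally controls square sums of this kind, as in \cite{NV1}. The point is to reach exponents $p\le1$. To do so we blow up the energy measure near a plane. Its first moment in the normal directions becomes a harmonic function. Its variance becomes a \emph{subharmonic} function, whose Laplacian dominates the energy of the necks. If the variance is nonzero, then $\beta$ grows at smaller scales. If it is zero, there is no neck and $\beta$ decays. This alternative makes $\beta^p$ summable without a construction of neck regions.

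Several ingredients are borrowed. The harmonic first moment is from Allard \cite{Al1}, and the use of dilations in the normal directions is from Simon \cite{Si}. Lemma \ref{lem:rigid} is a qualitative form of the best approximation theorem of \cite{NV1}. Control of radial neck energy by a Pohozaev identity is also central in \cite{NV2}. The passage from an $L^1$ estimate to the energy identity on a good slice follows the scheme of \cite{LR}. No result of \cite{NV1,NV2,W21} is used.

\medskip
\noindent\textbf{Notation.} We put $k=m-1$ and $r_l=2^{-l}$.

$\bullet$ Points of $\R^{m+1}$ are $X=(x,z)$, and $\R^m=\{z=0\}$. Balls in $\R^{m+1}$, $\R^m$ and $\R^k$ are $B_r$, $D_r$ and $B^k_r$. We put $B_r^+=B_r\cap\{z>0\}$ and $\alpha_k=|B_1^k|$.

$\bullet$ We also write $X=(y,t,z)$ with $y\in\R^k$, and $w=(t,z)=\rho(\cos\varphi,\sin\varphi)$. The plane $L=\{\rho=0\}$ is identified with $\R^k$.

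$\bullet$ $\partial_vU=(v\cdot\nabla)U$. Unless stated otherwise, constants depend only on $m$, $N$ and $\Lambda$.

\section{Monotonicity formula and partial regularity}\label{sec:2}

Let $u$ be stationary in $\Omega$, let $U$ be the even extension of $u^e$, and let $B=B_R(x_0)$ with $\overline{D_R(x_0)}\subset\Omega$. The following facts are in \cite[Section 4]{MS} and \cite[Section 2]{MPS}.

The map $U$ belongs to $H^1(B)$, is harmonic for $z\neq0$, takes values in the convex hull of $N$, and has its trace on $\R^m$ in $N$. It satisfies
\begin{equation}\label{eq:weak}
\int_{B^+}\nabla U\cdot\nabla\Psi=0
\end{equation}
for all bounded $\Psi\in H^1$ that vanish near $\partial B$ and have $\Psi(x,0)\in T_{U(x,0)}N$. This condition is equivalent to weak $1/2$-harmonicity of the trace. Finally,
\begin{equation}\label{eq:stat}
\int_B\Big(|\nabla U|^2\dv Y-2\sum_{j=1}^{m+1}\partial_jU\cdot\partial_{\partial_jY}U\Big)=0\qquad\text{for all }Y\in C^1_c(B,\R^{m+1}).
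\end{equation}
The references give \eqref{eq:stat} on $B^+$, for fields tangent to $\R^m$. In general, split $Y$ into its symmetric and antisymmetric parts under the reflection in $\R^m$. The first is tangent to $\R^m$, and the second contributes zero.

Put $\mu=|\nabla U|^2dX$ and $\Theta(Z,r)=r^{-k}\mu(B_r(Z))$. By \eqref{eq:stat}, the usual monotonicity formula holds at every center $Z$, whether on $\R^m$ or not:
\begin{equation}\label{eq:mono}
\Theta(Z,r)-\Theta(Z,r')=2\int_{B_r(Z)\setminus B_{r'}(Z)}\frac{|\partial_{X-Z}U(X)|^2}{|X-Z|^{k+2}}\,dX,\qquad r'<r .
\end{equation}

\begin{definition}
$\A_\Lambda(B)$ is the class of even maps $U$ on $B$ that have the properties listed above and satisfy $\Theta(Z,r)\le\Lambda$ whenever $B_r(Z)\subset B$.
\end{definition}

This class is invariant under dilations and under isometries of $\R^m$. By \cite[Lemma 2.9]{MPS}, $\int_{B_1^+(x)}|\nabla u^e|^2\le C\E_{1/2}(u,D_2(x))$ if $D_3(x)\subset\Omega$. Together with \eqref{eq:mono}, this shows that a stationary map $u\in\widehat H^{1/2}_\Lambda(D_4,N)$ satisfies
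\begin{equation}\label{eq:class}
u^e\in\A_{C\Lambda}(B_{1/4}(x))\qquad\text{for all }x\in\overline{D_1}.
\end{equation}

\begin{theorem}[Partial regularity, Scheven \cite{Sc}]\label{thm:eps}
There is $\ep_0=\ep_0(m,N)>0$ with the following property. If $U\in\A_\Lambda(B_r(x))$, $x\in\R^m$, and $\Theta(x,r)\le\ep_0$, then $U$ is smooth in $\overline{B^+_{r/2}(x)}$, and there
\[
r^j|\nabla^jU|\le C_j\,\Theta(x,r)^{1/2}\qquad(j\ge1).
\]
\end{theorem}

The estimates follow from smoothness in the standard way. In Fermi coordinates around $N$, the components of $U$ satisfy homogeneous Neumann or Dirichlet conditions and a system with quadratic growth in the gradient. Linear theory therefore gives the estimates when $r|\nabla U|$ is bounded. The usual point selection argument, based on \eqref{eq:mono}, reduces to that case.

Fix $\ep_1=2^{-k-1}\ep_0$. We call $(x,r)$ \emph{active} if $\Theta(x,r)>\ep_1$; then $(x,r')$ is active for $r'\ge r$. We define $\beta$ and $b$ for maps in $\A_\Lambda$ as in the introduction. Clearly $\beta^2\le\Lambda$. For $r\le R$ and $U\in\A_\Lambda(B_{2R}(x))$, Fubini's theorem gives
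\begin{equation}\label{eq:count}
\big|\{x'\in D_R(x):(x',r)\text{ is active}\}\big|\le\ep_1^{-1}\int_{D_R(x)}\Theta(x',r)\,dx'\le CR^kr .
\end{equation}

\begin{lemma}\label{lem:moment}
\emph{(1)} Let $f\ge0$ be continuous in $B_1$, with $f(X)\le Ar^{-m-1}\int_{B_r(X)}f$ whenever $B_r(X)\subset B_1$. Then $\sup_{B_{1/2}}f\le C(m,A)\int_{B_1}z^2f$.

\emph{(2)} If $U\in\A_\Lambda(B_r(x))$ and $(x,r)$ is not active, then in $B^+_{r/8}(x)$
\[
r^j|\nabla^jU|\le C_j\Big(r^{-k-2}\int_{B_r(x)}z^2\,d\mu\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
(1) After shrinking the ball we may assume that $M=\sup_{B_1}(1-|X|)^{m+3}f(X)$ is finite. Take $r=(1-|X|)/2$, and split $B_r(X)$ into $\{|z|<\kappa r\}$ and its complement. This gives $r^{m+3}f(X)\le C\kappa M+C\kappa^{-2}\int z^2f$. For small $\kappa$ the first term is absorbed.

(2) Let $x=0$ and $r=1$. By \eqref{eq:mono}, $\Theta(x',r')\le2^k\ep_1<\ep_0$ for $x'\in D_{1/2}$ and $r'\le1/2$. Theorem \ref{thm:eps} and interior estimates show that $f=|\nabla U|^2$ satisfies the hypothesis of (1) in $B_{1/2}$. Hence $\Theta(0,1/4)\le C\int z^2d\mu$, and we apply Theorem \ref{thm:eps} once more.
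\end{proof}

Now let $U_i\in\A_\Lambda(B_R)$ with $\mu_i\wto\mu$. The ratios $r^{-k}\mu(B_r(Z))$ are nondecreasing in $r$. The \emph{concentration set} consists of the points $x\in D_R$ at which their limit as $r\to0$ is at least $\ep_0$. It is relatively closed and has locally finite $\HH^k$-measure. Outside it, a subsequence of $U_i$ converges smoothly up to $\R^m$, by Theorem \ref{thm:eps}.

\begin{lemma}\label{lem:flat}
Let $U$ and $U_i$ belong to $\A_\Lambda(B_R)$, with $\mu_i\wto\mu$.
\begin{enumerate}
\item For $r<R$ we have $\int_{B_r}|\nabla_yU|^2\le C(r,R)\int_{B_R}\rho^2|\nabla U|^2$.
\item If $\nabla_yU_i\to0$ in $L^2_{\rm loc}$, then $\nabla_y\mu=0$ in distributions.
\item If $\int_{B_R}\rho^2d\mu_i\to0$, then $\mu=\vartheta\HH^k\llcorner L$ for a constant $\vartheta$, and $|\partial_tU_i|^2dX\wto\mu/2$. Either $\vartheta=0$ or $\ep_0\le\alpha_k\vartheta\le\Lambda$.
\end{enumerate}
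\end{lemma}

\begin{proof}
(1) Use $Y=\zeta^2w$ in \eqref{eq:stat}, where $\zeta$ is a smooth radial cutoff, so that $|\nabla_w\zeta|\le C\rho$. We obtain
\[
\int\zeta^2|\nabla_yU|^2\le C\int\rho^2|\nabla U|^2+C\int\zeta\,|\nabla_yU|\,\rho|\nabla U| ,
\]
and (1) follows.

(2) Use $Y=\psi v$ with $\psi\in C_c^1(B_R)$ and a constant vector $v\in L$.

(3) The form of $\mu$ follows from (1) and (2). The field $Y=t\psi e_t$ gives $\int\psi(|\nabla U_i|^2-2|\partial_tU_i|^2)\to0$. If $\alpha_k\vartheta<\ep_0$, the concentration set is empty, so $\mu$ is absolutely continuous and $\vartheta=0$.
\end{proof}

\section{Quantitative flatness and packing estimates}

We first show that there are few balls in which $\beta$ is large. Put
\[
\mathcal W(x,r)=r^{-2k-2}\int_{B_r(x)}\int_{B_r(x)}|\partial_{X-Z}U(X)|^2\,dX\,d\mu(Z).
\]

\begin{lemma}[Quantitative rigidity]\label{lem:rigid}
For every $\delta>0$ there is $\delta'>0$ such that $U\in\A_\Lambda(B_2)$ and $\mathcal W(0,2)\le\delta'$ imply $\beta(0,1)\le\delta$. Consequently, for $U\in\A_\Lambda(B_8)$,
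\begin{equation}\label{eq:bad}
\sum_{l\ge1}r_l^{-1}\big|\{x\in D_2:\beta(x,r_l)>\delta\}\big|\le C(\delta).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\mathcal W_i(0,2)\to0$ and $\beta_i(0,1)>\delta$. We may assume that $\mu_i\wto\mu$ in $B_2$, and $\mu\ne0$ because $\mu_i(B_1)\ge\delta^2$. Let $\kappa_1^i\ge\dots\ge\kappa_{m+1}^i$ be the eigenvalues of the second moment matrix of $\mu_i\llcorner B_2$ about its barycenter, with orthonormal eigenvectors $v_j^i$. For each $X$,
\[
\int_{B_2}|\partial_{X-Z}U_i(X)|^2\,d\mu_i(Z)\ge\sum_j\kappa_j^i\,|\partial_{v_j^i}U_i(X)|^2 .
\]
Hence $\kappa_j^i\int_{B_2}|\partial_{v_j^i}U_i|^2\to0$ for each $j$. After passing to a subsequence there are two cases.

If $\kappa_m^i\to0$, then $\mu$ is supported in a $k$-plane of $\R^{m+1}$. Since $\mu$ is absolutely continuous in $\{z\ne0\}$, it is supported in a $k$-plane of $\R^m$. Then $\beta_i(0,1)\to0$, a contradiction.

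If $\kappa_m^i\ge c>0$, let $v=\lim v^i_{m+1}$. The derivatives of $U_i$ orthogonal to $v$ tend to zero in $L^2(B_2)$, so \eqref{eq:stat} gives $(I-2v\otimes v)\nabla\mu=0$. Thus $\mu$ is a positive multiple of Lebesgue measure. Then $\kappa^i_{m+1}$ is also bounded below, and so $\mu_i(B_2)\to0$. This is again a contradiction.

For \eqref{eq:bad}, Fubini's theorem and \eqref{eq:mono} give
\[
\sum_{l\ge1}r_l^{-1}\int_{D_2}\mathcal W(x,2r_l)\,dx\le C\int_{B_3}\int_{B_2(Z)}\frac{|\partial_{X-Z}U(X)|^2}{|X-Z|^{k+2}}\,dX\,d\mu(Z)\le C,
\]
and we apply Chebyshev's inequality.
\end{proof}

The next proposition is the main step. It bounds a small Jones number by a small multiple of the averages of Jones numbers at other scales.

\begin{proposition}[Decay or growth]\label{prop:decay}
Let $0<p\le1$ and $\eta>0$. There are a dyadic number $\gamma\le1/64$ and a number $\delta>0$, depending only on $m,N,\Lambda,p,\eta$, with the following property. If $U\in\A_\Lambda(B_4)$ and $\beta(0,1)\le\delta$, then
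\begin{equation}\label{eq:decay}
b(0,\gamma)^p\le\eta\sum_{j\ge-1}2^{-jp/2}S_j,\qquad\text{where }\ S_j=r_j^{-1}\int_{D_1}b(x,r_j)^p\,dx .
\end{equation}
\end{proposition}

\begin{proof}
We choose $\gamma$ at the end. Suppose that no $\delta$ works for this $\gamma$. Then there are maps $U_i$ violating \eqref{eq:decay} with $h_i:=\beta_i(0,1)\to0$. The pair $(0,\gamma)$ is active for $U_i$, so $h_i>0$ and the optimal plane in \eqref{eq:beta} passes within $2\gamma$ of the origin for large $i$. We move this plane to $L$ by an isometry of $\R^m$. The old origin becomes a point $x_i$ with $|x_i|\le2\gamma$, and
\[
\int_{B_{3/4}}\rho^2\,d\mu_i\le h_i^2 .
\]
We work in the cylinder $\CC=\{|y|<1/2,\ \rho<1/2\}\Subset B_{3/4}$, and pass to subsequences without further comment. Since $\mu_i(B_{3\gamma})\ge\ep_1\gamma^k$, Lemma \ref{lem:flat} gives
\begin{equation}\label{eq:basic}
\mu_i\wto\vartheta\HH^k\llcorner L,\qquad \ep_0\le\alpha_k\vartheta\le\Lambda,\qquad \int_\CC|\nabla_yU_i|^2\le Ch_i^2 .
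\end{equation}

For large $i$ and all $x\in D_{1/8}$ we have $\Theta_i(x,2)\ge2^k\mu_i(B_{3/8})>\ep_1$ and $\beta_i(x,2)\ge ch_i$. Therefore $S^i_{-1}\ge ch_i^p$. Also $\beta_i(x_i,\gamma)\le C(\gamma)h_i$. The failure of \eqref{eq:decay} thus yields
\begin{equation}\label{eq:fail}
\beta_i(x_i,\gamma)^p\ge c\,\eta\,h_i^p,\qquad S_j^i\le C(\gamma,\eta)\,2^{jp/2}h_i^p\quad(j\ge0),
\end{equation}
with $c>0$ independent of $\gamma$.

\smallskip
\emph{Step 1: the limit away from $L$.} By Theorem \ref{thm:eps} and interior estimates, all derivatives of $U_i$ are $O(h_i)$ on compact subsets of the connected set $(\CC\cap\{z\ge0\})\setminus L$. Let $a_i=U_i(0,1/4,0)\in N$, with $a_i\to a$. Then $(U_i-a_i)/h_i$ converges smoothly on this set to a harmonic map $V$. On $\{z=0\}$, on both sides of $L$,
\[
V\in T_aN,\qquad \partial_zV\perp T_aN .
\]
Extend the component of $V$ in $T_aN$ evenly, and the normal component oddly. Then $V$ is harmonic in $\CC\setminus L$. The products $\partial_jV\cdot\partial_lV$ are the same as for the even extension, so they are the limits of $h_i^{-2}\partial_jU_i\cdot\partial_lU_i$ in $\CC\setminus L$. Hence there are nonnegative measures $\sigma$ and $\tau$ on $B^k_{1/2}\subset L$ such that, in $\CC$,
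\[
h_i^{-2}\rho^2\mu_i\wto\rho^2|\nabla V|^2dX+\sigma,\qquad h_i^{-2}|\nabla_yU_i|^2dX\wto|\nabla_yV|^2dX+\tau .
\]
In particular $\int_\CC\rho^2|\nabla V|^2\le1$ and $\nabla_yV\in L^2(\CC)$.

\smallskip
\emph{Step 2: the first moment is harmonic.} By the Cauchy--Schwarz inequality and \eqref{eq:basic},
\[
h_i^{-1}t\,\mu_i\wto\vartheta\,\xi\,\HH^k\llcorner L\qquad\text{for a function $\xi$ with }\ \vartheta\int_{B^k_{1/2}}\xi^2\le1 .
\]
Fix a smooth nonincreasing function $\chi_1$ with $\chi_1=1$ on $[0,1/2]$, $\chi_1'<0$ on $[1,2]$, and $\chi_1=0$ on $[3,\infty)$. For small $\ep>0$ let $\chi=\chi_\ep(\rho)=\chi_1(\rho/\ep)$. For fixed $\ep$, the terms of \eqref{eq:stat} that contain $\chi'$ are $O(h_i^2)$.

Let $\phi\in C_c^\infty(B^k_{1/2})$, and use $Y=\chi(\phi e_t-t\nabla\phi)$ in \eqref{eq:stat}. The mixed terms $\partial_tU_i\cdot\partial_{\nabla\phi}U_i$ cancel. By \eqref{eq:basic} we get $\int\chi\,t\,\Delta\phi\,d\mu_i=O(h_i^2)$. Therefore $\xi$ is harmonic.

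Next use $Y=\chi\,t\,\phi\nabla\xi$. We get
\[
\frac2{h_i}\int\chi\phi\,\partial_tU_i\cdot\partial_{\nabla\xi}U_i=\frac1{h_i}\int\chi\,t\dv(\phi\nabla\xi)\,d\mu_i+O(h_i)\longrightarrow-\vartheta\int\phi|\nabla\xi|^2 .
\]
For $\phi\ge0$, expand the nonnegative quantity $h_i^{-2}\int\chi\phi\,|\nabla_yU_i+h_i\,\partial_tU_i\otimes\nabla\xi|^2$. Let $i\to\infty$, using Lemma \ref{lem:flat}(3), and then let $\ep\to0$. This gives
\begin{equation}\label{eq:tilt}
\tau\ge\frac\vartheta2\,|\nabla\xi|^2\,dy .
\end{equation}

Define the \emph{variance} $\lambda=\sigma-\vartheta\xi^2dy$. If $\psi\in C_c(\CC)$ and $f_i\to f$ are continuous functions of $y$ converging locally uniformly, then
\begin{equation}\label{eq:height}
h_i^{-2}\int\psi\big((t-h_if_i)^2+z^2\big)d\mu_i\longrightarrow\int\psi\rho^2|\nabla V|^2+\int\psi\,d\lambda+\vartheta\int_L\psi\,(\xi-f)^2 .
\end{equation}
Taking $f_i=\xi$ and concentrating $\psi\ge0$ on $L$, we see that $\lambda\ge0$.

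\smallskip
\emph{Step 3: the angular derivative is regular.} The map $F=\partial_\varphi V$ is harmonic in $\CC\setminus L$. It belongs to $L^2(\CC)$ since $|F|\le\rho|\nabla V|$, and it has mean zero on every circle around $L$.

Let $\psi\in C_c^\infty(\CC)$, and let $\psi_1$ be $\psi$ minus its circular average. Since $\psi_1$ vanishes on $L$, we have $|\Delta(\chi_\ep\psi_1)|\le C/\ep$. Hence
\[
\Big|\int F\Delta\psi\Big|=\Big|\int F\Delta\psi_1\Big|=\Big|\int F\Delta(\chi_\ep\psi_1)\Big|\le C\|F\|_{L^2(\CC\cap\{\rho<3\ep\})}\longrightarrow0 .
\]
So $F$ is harmonic in all of $\CC$. It vanishes on $L$ because its circular means vanish. Thus
\begin{equation}\label{eq:ang}
\rho^{-1}|\partial_\varphi V|\ \text{ is locally bounded in }\CC .
\end{equation}

\smallskip
\emph{Step 4: the variance is subharmonic.} Use $Y=\chi\,(\phi\,w-\frac12\rho^2\nabla\phi)$ in \eqref{eq:stat}. The mixed terms without $\chi'$ cancel, and we find
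\begin{align*}
0=\int\Big[&2\chi\phi|\nabla_yU_i|^2-\tfrac12\chi\rho^2|\nabla U_i|^2\Delta\phi+\phi\rho\chi'\big(|\nabla U_i|^2-2|\partial_\rho U_i|^2\big)\\
&+\rho^2\chi'\,\partial_\rho U_i\cdot\partial_{\nabla\phi}U_i+\chi\rho^2\,\nabla^2\phi(\nabla_yU_i,\nabla_yU_i)\Big].
\end{align*}
Divide by $h_i^2$, let $i\to\infty$, and then let $\ep\to0$. The first two terms converge to $2\int\phi\,d\tau-\frac12\int\Delta\phi\,d\sigma$. The last term is $O(\ep^2)$. The fourth tends to zero because $\rho|\chi'|\le C$ and $\rho\nabla V,\nabla_yV\in L^2$. In the third term,
\[
|\nabla V|^2-2|\partial_\rho V|^2=|\nabla_yV|^2+\rho^{-2}|\partial_\varphi V|^2-|\partial_\rho V|^2 ,
\]
and the first two summands contribute nothing in the limit, by \eqref{eq:ang}. Since $\chi'\le0$, we obtain
\[
\int\Delta\phi\,d\sigma=4\int\phi\,d\tau+2\lim_{\ep\to0}\int\phi\,\rho|\chi_\ep'|\,|\partial_\rho V|^2 .
\]
By \eqref{eq:tilt}, $\Delta(\vartheta\xi^2)=2\vartheta|\nabla\xi|^2\le4\tau$. Therefore, for all $\phi\ge0$,
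\begin{equation}\label{eq:sub}
\int\Delta\phi\,d\lambda\ \ge\ 2\lim_{\ep\to0}\int\phi\,\rho|\chi_\ep'|\,|\partial_\rho V|^2\ \ge\ 0 .
\end{equation}
So $\lambda$ is a subharmonic distribution. In particular, it is a locally integrable function.

\smallskip
\emph{Step 5: the variance vanishes.} Let $r=r_j\le1/4$, and let $x=(y,t)$ with $|y|<1/2-r$ and $|t|<r/2$. By \eqref{eq:basic}, $\liminf_i\Theta_i(x,r)\ge2^{-k}\ep_0$, so $(x,r)$ is active for large $i$. We claim that
\begin{equation}\label{eq:lower}
\liminf_{i\to\infty}h_i^{-2}\beta_i(x,r)^2\ge r^{-k-2}\lambda\big(B^k_{r/2}(y)\big).
\end{equation}

Write the optimal plane for $B_r(x)$ as $\{z=0,\ c_it=g_i(y)\}$, where $g_i$ is affine, $c_i\ge0$ and $c_i^2+|\nabla g_i|^2=1$. Comparison with $L$ gives $\int_{B_r(x)}g_i^2\,d\mu_i\le Ch_i^2$. By \eqref{eq:basic}, the quadratic forms $g\mapsto\int_{B_r(x)}g^2d\mu_i$ on affine functions of $y$ are uniformly positive definite for large $i$. Hence $g_i=O(h_i)$ and $c_i\to1$. Along a subsequence realizing the lower limit, $f_i=g_i/(c_ih_i)$ converges. The squared distance to the plane is at least $c_i^2((t-h_if_i)^2+z^2)$, so \eqref{eq:height} proves \eqref{eq:lower}.

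Now integrate the $p/2$-th power of \eqref{eq:lower} in $x$. Fatou's lemma and \eqref{eq:fail} give
\[
\int_{|y|<1/2-r}\Big(r^{-k}\lambda\big(B^k_{r/2}(y)\big)\Big)^{p/2}dy\le r^p\liminf_{i\to\infty}h_i^{-p}S_j^i\le C(\gamma,\eta)\,r^{p/2}.
\]
Let $j\to\infty$. Since $\lambda$ is a function, Lebesgue's differentiation theorem and Fatou's lemma show that $\lambda=0$.

\smallskip
\emph{Step 6: decay.} By \eqref{eq:sub} with $\lambda=0$, by \eqref{eq:ang}, and since $\nabla_yV\in L^2$, we have
\[
\int_{K\cap\{\ep<\rho<2\ep\}}|\nabla V|^2\longrightarrow0\qquad\text{as }\ep\to0,\text{ for each compact }K\subset\CC .
\]
Hence $\int_{K\cap\{\ep<\rho<2\ep\}}|\nabla V|=o(\ep)$. Thus $\nabla V$ is locally integrable, and $V\in W^{1,1}_{\rm loc}(\CC)$ because $L$ has codimension two. For $\psi\in C_c^\infty(\CC)$,
\[
\int\nabla V\cdot\nabla\psi=\lim_{\ep\to0}\int(1-\chi_\ep)\nabla V\cdot\nabla\psi=\lim_{\ep\to0}\int\psi\,\chi_\ep'\,\partial_\rho V=0 .
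\]
So $V$ is harmonic in $\CC$, and Lemma \ref{lem:moment}(1) gives $|\nabla V|\le C$ in $B_{1/4}$.

Let $f$ be the affine Taylor polynomial of $\xi$ at $0$. Then $\vartheta(\xi-f)^2\le C|y|^4$ for $|y|\le1/4$. Use the plane $\{z=0,\ t=h_if(y)\}$ in \eqref{eq:beta}, and apply \eqref{eq:height} with a cutoff $\psi$ that equals $1$ on $B_{3\gamma}$ and is supported in $B_{4\gamma}$. We get
\[
\limsup_{i\to\infty}h_i^{-2}\beta_i(x_i,\gamma)^2\le C\gamma^{-k-2}\gamma^{k+4}=C\gamma^2 ,
\]
with $C$ independent of $\gamma$. This contradicts \eqref{eq:fail} if $\gamma$ was chosen small enough in terms of $m,N,\Lambda,p,\eta$.
\end{proof}

\begin{proposition}\label{prop:pack}
Let $U\in\A_\Lambda(B_8)$ and $p>0$. Then the function
\[
G_p(x)=1+\sum_{l\ge0}r_l^{-1}b(x,r_l)^p
\]
satisfies $\int_{D_1}G_p\le C(m,N,\Lambda,p)$.
\end{proposition}

\begin{proof}
Since $b$ is bounded, we may assume that $p\le1$. Let $\zeta(x)=\min\{1,(2-|x|)_+\}$ and
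\[
F_l=r_l^{-1}\int\zeta(x)\,b(x,r_l)^p\,dx .
\]
By \eqref{eq:count}, $r_l^{-1}\int_{D_3}b(x,r_l)^p\,dx\le C$ for all $l\ge0$. In particular $F_l\le C$.

Take $\gamma=2^{-l_0}$ and $\delta$ from Proposition \ref{prop:decay}, with $\eta$ to be chosen. Let $l\ge1$ and $x\in D_2$. If $\beta(x,r_l)\le\delta$, the rescaled form of \eqref{eq:decay} reads
\[
b(x,\gamma r_l)^p\le\eta\sum_{j\ge-1}2^{-jp/2}\,r_l^{-k}r_{l+j}^{-1}\int_{D_{r_l}(x)}b(x',r_{l+j})^p\,dx' .
\]
Multiply by $\zeta(x)/(\gamma r_l)$, and integrate over those $x$ for which $\beta(x,r_l)\le\delta$ and $(x,\gamma r_l)$ is active. For fixed $x'$, the set of such $x$ in $D_{r_l}(x')$ has measure at most $Cr_l^k\gamma r_l$, by \eqref{eq:count}. Also $\zeta(x)\le\zeta(x')+r_l$. Therefore
\[
F_{l+l_0}\le\frac C{\gamma r_l}\big|\{x\in D_2:\beta(x,r_l)>\delta\}\big|+C_*\eta\sum_{j\ge-1}2^{-jp/2}\,(F_{l+j}+r_l),
\]
where $C_*$ does not depend on $\gamma$ or $\eta$. Choose $\eta$ so that $C_*\eta\sum_{j\ge-1}2^{-jp/2}\le1/2$.

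Put $\Phi_n=\sum_{l=0}^nF_l$. Since $F_l\le C$, we have
\[
\sum_{l=1}^nF_{l+j}\le\Phi_n+C(j+1),\qquad \sum_{l=1}^nF_{l+l_0}\ge\Phi_n-C(l_0+1).
\]
Summing over $1\le l\le n$ and using \eqref{eq:bad}, we get $\Phi_n\le C(p)+\Phi_n/2$. This bounds $\Phi_n$ independently of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pack}]
Cover $D_1$ by finitely many discs of radius $1/32$. By \eqref{eq:class}, Proposition \ref{prop:pack} applies to each of them after a dilation by the factor $32$.
\end{proof}

\section{Proof of Theorems \ref{thm:int} and \ref{thm:EI}}

Let $U\in\A_\Lambda(B_8)$ and $x\in D_1$. Define
\[
r(x)=\inf\big(\{1\}\cup\{r_l:\ l\ge0,\ (x,r_l)\text{ is active}\}\big).
\]
The set $\{r(x)=0\}$ has $\HH^k$-measure zero, because $|\nabla U|^2$ is integrable. If $r(x)>0$, then $(x,r(x)/2)$ is not active. Since $|z|\le\dist(X,P)$ for every plane $P\subset\R^m$, Lemma \ref{lem:moment}(2) gives
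\begin{equation}\label{eq:near}
|\nabla^jU|\le C_j\,\beta(x,r(x))\,r(x)^{-j}\qquad\text{in }B^+_{r(x)/16}(x).
\end{equation}
If $r_l\ge r(x)$ and $r_l/32\le z\le r_l/16$, interior estimates for harmonic functions give
\[
|\nabla^jU(x,z)|\le C_j\,\beta(x,r_l)\,r_l^{-j}.
\]
For $1/16\le z\le1$ all derivatives are bounded. For every $r_l\ge r(x)$, either $(x,r_l)$ is active or $l=0$. Consequently, whenever $r(x)>0$,
\begin{equation}\label{eq:point}
\sup_{0<z<1}|\nabla U(x,z)|+\int_0^1|\nabla^2U(x,z)|\,dz\le CG_1(x),\qquad |\nabla^jU(x,0)|^{1/j}\le C_jG_{1/j}(x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Combine \eqref{eq:point} with Proposition \ref{prop:pack}, using the same covering as above and interior estimates for $z\ge1/32$. This gives all the stated bounds. It also shows that $u^e\in W^{2,1}(D_1\times(0,1))$, so its trace $u$ belongs to $W^{1,1}(D_1)$.
\end{proof}

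\begin{proof}[Proof of Theorem \ref{thm:EI}]
The even extensions satisfy $\mu_i\wto\mu=|\nabla U|^2dX+4\nu$, and $\nu$ is supported in the concentration set $\Sigma$. At $\HH^k$-a.e.\ point of $\Sigma$ the measure $|\nabla U|^2dX$ has $k$-density zero, so $\nu$ has a positive and finite $k$-density there. Preiss's theorem \cite{Pr} gives the form of $\nu$ stated in \eqref{eq:defect}. It follows that, for $\HH^k$-a.e.\ $x\in\Sigma$, the blow-ups of $\mu$ at $x$ converge to $4\theta(x)\HH^k\llcorner T_x\Sigma$.

Fix such a point, write $\theta=\theta(x)$, and choose coordinates in which $T_x\Sigma=L$ and $\mathbf n=e_t$. By a diagonal argument there are $\ell_i\to0$ such that the maps $U_i=u_i^e(x+\ell_i\,\cdot)$ have energy measures converging to $4\theta\HH^k\llcorner L$ in $\R^{m+1}$. After enlarging $\Lambda$, they belong to $\A_\Lambda(B_R)$ for each fixed $R$ and all large $i$. By Lemma \ref{lem:flat} and Theorem \ref{thm:eps}, $\nabla_yU_i\to0$ in $L^2_{\rm loc}$, and $\nabla U_i\to0$ locally uniformly outside $L$.

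\smallskip
\emph{Step 1: a good slice.} Let $e_i(y)=\int\chi_1(\rho)|\nabla U_i(y,w)|^2\,dw$. Testing \eqref{eq:stat} with $\chi_1(\rho)$ times vector fields on $\R^k$, we get
\[
\nabla e_i=\dv A_i+A_i'\quad\text{in }B_2^k,\qquad \|A_i\|_{L^1}+\|A_i'\|_{L^1}\to0 .
\]
Allard's strong constancy lemma \cite{Al2} states that nonnegative functions with this property, if bounded in $L^1$, differ from constants by a sequence tending to zero in $L^1_{\rm loc}$. Hence $e_i\to4\theta$ in $L^1(B_1^k)$.

Put $Q=(-\frac12,\frac12)\times(0,1)$. By the weak $L^1$ bound for the maximal function, Proposition \ref{prop:pack} and Chebyshev's inequality, we can choose $y_i\in B^k_{1/2}$ such that
\begin{gather}
\int_Q|\nabla U_i(y_i,w)|^2\,dw\to2\theta,\label{eq:s1}\\
\sup_{0<r\le1}r^{-k}\int_{\{|y-y_i|<r,\ \rho<2\}}|\nabla_yU_i|^2\to0,\label{eq:s2}\\
\int_{-1/2}^{1/2}G^i_{1/2}(y_i,t)\,dt\le C.\label{eq:s3}
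\end{gather}
We can also arrange that $r(y_i,t)>0$ for all $|t|\le1/2$, since an $\HH^k$-null set has a null projection on $L$. We take $I_i=x+\ell_i(\{y_i\}\times[-\frac12,\frac12])$. The first limit in assertion (3) is then \eqref{eq:s1}.

\smallskip
\emph{Step 2: the necks carry no energy.} For $w=(t,z)\in Q$ let
\[
q_i(w)=z\,|\nabla U_i(y_i,w)|,\qquad M_i(t)=\sup_{0<z<1}|\nabla U_i(y_i,t,z)| .
\]
Since $G_1\le CG_{1/2}$, \eqref{eq:point} and \eqref{eq:s3} give $\int M_i\,dt\le C$. Hence, for every $\ep>0$,
\begin{equation}\label{eq:neck}
\int_{\{q_i<\ep\}}|\nabla U_i(y_i,w)|^2\,dw\le\int_{-1/2}^{1/2}\int_0^\infty\min\Big\{M_i(t),\frac\ep z\Big\}^2dz\,dt=2\ep\int_{-1/2}^{1/2} M_i\,dt\le C\ep .
\end{equation}

\smallskip
\emph{Step 3: the bubbles.} Let $w_i=(t_i,z_i)\in Q$ satisfy $\liminf q_i(w_i)>0$. Then $w_i\to0$. The maps
\[
W_i(X)=U_i\big((y_i,t_i,0)+z_iX\big)
\]
belong to $\A_\Lambda(B_R)$ for each $R$ and all large $i$. By \eqref{eq:s2}, $\nabla_yW_i\to0$ in $L^2_{\rm loc}$. A subsequence therefore converges, weakly in $H^1_{\rm loc}$ and smoothly in $\{z>0\}$, to a bounded map $\omega(t,z)$ that is harmonic for $z>0$. It is nonconstant because $|\nabla\omega(0,1)|>0$. It has finite Dirichlet energy on $\R^2_+$ because $\Theta\le\Lambda$.

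By Lemma \ref{lem:flat}(2), the limiting energy measure is invariant in $y$. So the concentration set of $W_i$ has the form $\R^k\times T$ with $T\subset\R$, and $T$ is finite because $\Theta\le\Lambda$. Outside this set the convergence is smooth up to $\R^m$. Thus $\omega$ satisfies the free boundary condition on $\R\setminus T$. Points have zero capacity in the plane, so $\omega$ satisfies \eqref{eq:weak}. Its trace, also called $\omega$, is therefore a half-harmonic line, and $\E(\omega)=\frac12\int_{\R^2_+}|\nabla\omega|^2$. Being smooth, $\omega$ is stationary. Theorem \ref{thm:eps}, applied on arbitrarily large balls, gives $\E(\omega)\ge c(m,N)>0$.

Give $\R^2_+$ its hyperbolic metric, with balls $\mathbb B_R(w)$. Suppose that $w_i^1,\dots,w_i^J$ are sequences as above, with limits $\omega_1,\dots,\omega_J$, whose mutual hyperbolic distances tend to infinity. For fixed $R$ and large $i$, the balls $\mathbb B_R(w_i^j)$ are disjoint and lie in $Q$. By smooth convergence,
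\begin{equation}\label{eq:bub}
\int_{\mathbb B_R(w_i^j)}|\nabla U_i(y_i,w)|^2\,dw\longrightarrow\int_{\mathbb B_R((0,1))}|\nabla\omega_j|^2 .
\end{equation}
So \eqref{eq:s1} gives $\sum_j\E(\omega_j)\le\theta$, and $J$ is bounded.

After finitely many extractions of subsequences we can therefore assume that no further sequence can be added to the family. This means that for each $\ep>0$ there is $R$ such that
\begin{equation}\label{eq:cover}
\{q_i\ge\ep\}\subset\bigcup_{j=1}^J\mathbb B_R(w_i^j)\qquad\text{for all large }i .
\end{equation}
Combining \eqref{eq:s1}, \eqref{eq:neck}, \eqref{eq:bub} and \eqref{eq:cover}, we get $\theta\le\sum_j\E(\omega_j)+C\ep$. Hence
\[
\theta=\sum_{j=1}^J\E(\omega_j).
\]
Assertions (1) and (2) hold with $x_i^j=x+\ell_i(y_i,t_i^j)$ and $r_i^j=\ell_iz_i^j$.

\smallskip
\emph{Step 4: the necks carry no length.} Let $W_i^j$ and $T_j$ be the rescaled maps and the finite set associated with $w_i^j$. Let $K_j\subset\R\setminus T_j$ be compact. We claim that the sets $t_i^j+z_i^jK_j$ are pairwise disjoint for large $i$.

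Otherwise two of them meet along a subsequence, say those with indices $j\neq l$, where $z_i^l\le z_i^j$. Since the hyperbolic distance diverges, $z_i^l/z_i^j\to0$, and $(t_i^l-t_i^j)/z_i^j$ subconverges to a point of $K_j$. Near that point $\nabla W_i^j$ is uniformly bounded. So $q_i(w_i^l)\le Cz_i^l/z_i^j\to0$, a contradiction. The claim and the smooth convergence on $K_j$ give
\[
\liminf_{i\to\infty}\int_{-1/2}^{1/2}|\partial_tU_i(y_i,t,0)|\,dt\ge\sum_j\int_\R|\omega_j'| .
\]

For the opposite inequality, write $r=r(y_i,t)$ and $n_i(t)=r\,|\nabla U_i(y_i,t,0)|$. Fix a small $\ep>0$. By \eqref{eq:near}, $n_i(t)\le C\beta_i((y_i,t),r)$. So on $\{n_i<\ep\}$ we have
\[
|\nabla U_i(y_i,t,0)|\le\ep^{1/2}\,n_i^{1/2}/r\le C\ep^{1/2}G^i_{1/2}(y_i,t).
\]
By \eqref{eq:s3}, this set contributes at most $C\ep^{1/2}$ to the length.

Now let $n_i(t)\ge\ep$. The bound $|\nabla^2U_i|\le Cr^{-2}$ from \eqref{eq:near} gives $q_i(t,c\ep r)\ge c\ep^2/2$ for a small constant $c$. By \eqref{eq:cover}, there are an index $j$ and a number $R'=R'(\ep)$ such that
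\[
|t-t_i^j|\le R'z_i^j,\qquad r\ge z_i^j/R' .
\]
Put $t'=(t-t_i^j)/z_i^j$. By \eqref{eq:near}, $|\nabla W_i^j|\le CR'$ in the ball of radius $1/(16R')$ around $(0,t',0)$. Such points $t'$ cannot accumulate at $T_j$ as $i\to\infty$. Hence, for large $i$, they lie in a fixed compact subset of $\R\setminus T_j$, where the convergence is smooth. It follows that
\[
\limsup_{i\to\infty}\int_{-1/2}^{1/2}|\partial_tU_i(y_i,t,0)|\,dt\le\sum_j\int_\R|\omega_j'|+C\ep^{1/2}.
\]
Letting $\ep\to0$ completes the proof of (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The harmonic extension of a half-harmonic line in $\mathbb S^{d-1}$ parametrizes a branched minimal disc with free boundary in the unit ball. By Fraser and Schoen \cite{FS}, its image is an equatorial disc. It is then a finite Blaschke product up to isometries and conformal changes of variable \cite[Section 4]{MS}. Its energy is $\pi$ times the absolute value of its degree, and Theorem \ref{thm:EI} gives the result.
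\end{proof}

\end{document}
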